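# Localized oblique bands in plane Poiseuille flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Extending formal results of [HS, DHS] and conditional results of [AM2], we prove that at every sufficiently large Reynolds number the three-dimensional Navier–Stokes equations in a plane channel have traveling waves that are periodic along an oblique line and converge exponentially to Poiseuille flow away from it. No spectral hypothesis or numerical input is used. The waves are packets of Tollmien–Schlichting modes. Their envelope is close to the Hocking–Stewartson pulse, which we show to be nondegenerate for all values of its chirp. Existence of the pulse depends on the Landau constant, which we never compute. Instead, conservation of mass forces a mean flow whose contribution to this constant is explicit and varies with the tilt of the band, and this suffices to exclude the bad values.

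**Contents.** 1. Introduction. 2. Preliminaries. 3. Multiscale expansion: the amplitude equation. 4. Lyapunov–Schmidt reduction: existence. 5. The neutral curve. 6. From the neutral curve to localized bands.

## 1. Introduction

In this paper we construct spatially localized traveling waves of viscous flow between two parallel walls. Let $x\in\mathbb R^2$, $z\in(-1,1)$ and $U=1-z^2$. In viscous units, Poiseuille flow at Reynolds number $R$ is $RUe_1$, and a disturbance $u$ satisfies

$$\partial_tu+RU\partial_1u+RU'u_3e_1+\operatorname{div}(u\otimes u)+\nabla P=\Delta u,\qquad \operatorname{div}u=0,\qquad u|_{z=\pm1}=0. \tag{1.1}$$

### 1.1. Localized states in channel flow

Turbulence in a channel first appears in patches and oblique stripes surrounded by laminar flow. This has prompted a search for exact solutions with the same geometry. Localized solutions have been computed for Couette flow [SGB] and for Poiseuille flow [GB, ZE], and obliquely localized traveling waves of (1.1) were computed in [PDH].

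Rigorous results are much more limited. Linear instability at large $R$, predicted by Heisenberg and Lin [Li], was proved in [GGN]; see also [AH]. Li, Wang and Zhang [LWZ] recently constructed both branches of the neutral curve at large $R$, together with the traveling waves that bifurcate from them. Those waves are periodic and fill the channel. To our knowledge, no localized traveling wave of (1.1) has been shown to exist without unproved hypotheses.

### 1.2. Amplitude equations

#### 1.2.1. The pulse of Hocking–Stewartson

Formally, the envelope of a packet of nearly neutral modes obeys a complex Ginzburg–Landau equation [SS]

$$A_T=aA_{XX}+bA+\gamma|A|^2A .$$

Hocking and Stewartson [HS] found pulses with profile $\operatorname{sech}^{1+i\nu}$. They exist for suitable $b$ whenever $\gamma/a\notin(-\infty,0]$; see [La] for other solutions.

In three dimensions the packet also drives a mean pressure field [DHS], which changes $\gamma$. Solving for a conserved mean mode in terms of $|A|^2$ and absorbing it into the cubic coefficient is the step called Darcy reduction in the general setting of [WZ].

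#### 1.2.2. The reversible case of Afendikov–Mielke

Afendikov and Mielke [AM1, AM2] used spatial dynamics to turn these pulses into spanwise-localized solutions of (1.1). Their conclusions rest on numerically computed spectral data and Ginzburg–Landau coefficients. They also use the reflection $x_2\mapsto-x_2$, which an oblique band does not respect.

### 1.3. Main results

For a unit vector $n\in\mathbb R^2$, let $n^\perp$ be its rotation by $\pi/2$.

**Theorem 1.1.** *There is $R_0$ such that for every $R\ge R_0$ there is $\theta_0>0$ with the following property. Let $0<|\theta|<\theta_0$ and $n=(\sin\theta,\cos\theta)$. Then for all small $\varepsilon>0$, (1.1) has a smooth solution $u=V_\varepsilon(x-v_\varepsilon t,z)$ with bounded pressure, periodic in the direction $n^\perp$, such that*

$$\Big|V_\varepsilon(x,z)-2\varepsilon\alpha\operatorname{Re}\big(\operatorname{sech}^{1+i\nu}(\varepsilon n\cdot x)\,e^{ik_\varepsilon\cdot x}u_0(z)\big)\Big|\le C\varepsilon^2e^{-\varepsilon|n\cdot x|/2}. \tag{1.2}$$

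*Here $u_0(z)e^{ik_0\cdot(x-v_0t)}$ is a nonzero neutral mode of the linearized equations, and $(k_\varepsilon,v_\varepsilon)=(k_0,v_0)+O(\varepsilon^2)$. The mode and the constants $\alpha>0$, $\nu\in\mathbb R$, $C$ depend only on $(R,\theta)$.*

The proof has three parts.

First, Theorem 3.1 shows that the Hocking–Stewartson pulse is nondegenerate for every $\nu$. Its even half is the transversality condition studied in [AM1]. Its odd half selects the speed of the band and replaces reversibility. This yields a general bifurcation result, Theorem 4.1, whose only nonlinear assumption is $\gamma/a\notin(-\infty,0]$.

Second, Proposition 5.1 supplies the linear information on the upper branch of the neutral curve.

Third, a single two-dimensional neutral mode generates, by Squire's transformation [Sq], a one-parameter family of oblique packets. Lemma 6.1 shows that $a$ and $\gamma$ are both affine in this parameter. The part of $\gamma$ that is hard to compute is constant, and the slope comes entirely from the mean flow. Hence $\operatorname{Im}(\gamma\bar a)$ is a quadratic polynomial whose leading coefficient is determined by linear theory. We show that this coefficient does not vanish identically.

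### 1.4. Discussion and open problems

The threshold $R_0$ is not effective, because the last step discards at most two Reynolds numbers without locating them. Larger tilts would require the nonresonance condition (H3) below along other lines of wave vectors.

Our waves have small amplitude and lie over a linearly unstable background. We make no claim about their stability, or about a connection with the finite-amplitude waves of [PDH] at much lower $R$. It would be interesting to carry out the construction near the critical Reynolds number, now rigorously enclosed in [WB]. Existence of waves localized in both horizontal directions remains open.

## 2. Preliminaries

Unmarked norms are those of $L^2(-1,1)$, and $\langle\kappa\rangle=(1+|\kappa|^2)^{1/2}$. Dot products are bilinear.

Write $k=\kappa e$ with $e=(\cos\vartheta,\sin\vartheta)$, and set

$$\sigma=\kappa^2,\qquad \beta=Rk_1,\qquad \nabla_k=(ik,\partial_z),\qquad \Delta_\sigma=\partial_z^2-\sigma .$$

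Divergence-free fields with wave vector $k\neq0$ that vanish on the walls are

$$J_k(\psi,\chi)=\psi'e-i\kappa\psi e_3+\chi e^\perp,\qquad (\psi,\chi)\in\mathcal H=H_0^2\times H_0^1 .$$

We allow $\kappa$ of either sign, and $J_{-k}$ means that $\kappa$ is replaced by $-\kappa$. At $\kappa=0$ the formula retains the direction $e$, and gives the horizontal fields with zero flux in that direction.

For a symmetric tensor $F\in L^2$, let $u=G(k,\lambda)F\in J_k\mathcal H$ solve

$$\int(\lambda+i\beta U)u\cdot v+RU'u_3v_1+\nabla_ku:\nabla_{-k}v=\int F:\nabla_{-k}v\qquad\text{for all }v\in J_{-k}\mathcal H. \tag{2.1}$$

In Fourier variables, (1.1) reads $\hat u=G\,\widehat{u\otimes u}$.

The left side of (2.1) defines a Fredholm operator of index zero on $\mathcal H$, entire in $(\kappa,\vartheta,\lambda)$. It is triangular. For real $k$ and imaginary $\lambda$ its $\chi$-block $\lambda+i\beta U-\Delta_\sigma$ is coercive. Thus $G$ exists there unless $\lambda$ is an eigenvalue of the Orr–Sommerfeld problem

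$$(\lambda+i\beta U)\Delta_\sigma\psi+2i\beta\psi=\Delta_\sigma^2\psi,\qquad\psi\in H_0^2. \tag{2.2}$$

If such an eigenvalue is imaginary, testing with $\bar\psi$ gives $\|\Delta_\sigma\psi\|^2\le2|\beta|\|\psi'\|\|\psi\|$. Hence

$$\beta\ne0\quad\text{and}\quad\sigma^{3/2}\le|\beta|. \tag{2.3}$$

**Hypothesis 1.** We are given $R$, a unit vector $n$, a vector $k_0$ not parallel to $n$, and $\omega_0\in\mathbb R$, such that:

- **(H1)** $\lambda_0=-i\omega_0$ is an algebraically simple eigenvalue of (2.2) at $k_0$. We write $\lambda(k)$ for its continuation.
- **(H2)** $s_0:=i\partial_n\lambda(k_0)$ is real, while $a:=-\frac12\partial_n^2\lambda(k_0)$ and $d:=\partial_{n^\perp}\lambda(k_0)$ have nonzero real parts.
- **(H3)** Define $v_0$ by $v_0\cdot k_0=\omega_0$ and $v_0\cdot n=s_0$. For $k\in\mathbb Zk_0+\mathbb Rn$ with $k\ne\pm k_0$, the number $-iv_0\cdot k$ is not an eigenvalue of (2.2) at $k$.

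Let $u_0\in J_{k_0}\mathcal H$ and $u^\dagger\in J_{-k_0}\mathcal H$ be the right and left null vectors of (2.1) at $(k_0,\lambda_0)$, with $\int u_0\cdot u^\dagger=1$. By triangularity, $u^\dagger$ has no $e^\perp$ component. Put

$$\mathfrak f(F)=\int F:\nabla_{-k_0}u^\dagger .$$

On the line $\mathbb Rn$ we always take $e=n$.

**Lemma 2.1.** *Assume Hypothesis 1. Near $(k_0,\lambda_0)$,*

$$G(k,\lambda)=\frac{\Pi(k)}{\lambda-\lambda(k)}+\text{holomorphic},\qquad \Pi(k_0)F=\mathfrak f(F)u_0, \tag{2.4}$$

*with $\Pi$ holomorphic. For each neighborhood $\mathcal N$ of $\{\pm k_0\}$ there are $\eta,C>0$ with the following property. If $k^0\in(\mathbb Zk_0+\mathbb Rn)\setminus\mathcal N$ has polar coordinates $(\kappa^0,\vartheta^0)$, then $G$ is holomorphic on*

$$|\kappa-\kappa^0|+|\lambda+iv_0\cdot k^0|\le\eta\langle\kappa^0\rangle,\qquad|\vartheta-\vartheta^0|\le\eta,$$

*and there $\|G\|_{L^2\to C^0}\le C\langle\kappa^0\rangle^{-1/2}$.*

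*Proof.* Formula (2.4) is the Laurent expansion at a simple eigenvalue.

Give $\mathcal H$ the norm $N=\|\nabla_{k^0}J_{k^0}(\psi,\chi)\|$. At the real point $(k^0,-iv_0\cdot k^0)$, taking $v=\bar u$ shows that the real part of the form is at least $N^2-2R\|u\|^2$. This exceeds $N^2/2$ for large $|\kappa^0|$. For bounded $\kappa^0$, the form is uniformly invertible by (H3) and compactness.

The stated perturbations change the form by $O(\eta)$ in the norm $N$, so uniform invertibility persists for small $\eta$. Thus $\|u'\|+\langle\kappa^0\rangle\|u\|\lesssim\|F\|$, and we conclude by $\|u\|_\infty^2\le2\|u\|\|u'\|$. ∎

## 3. Multiscale expansion: the amplitude equation

### 3.1. The coefficients

We seek a wave depending on $X=\varepsilon n\cdot(x-v_\varepsilon t)$ and $\phi=k_\varepsilon\cdot(x-v_\varepsilon t)$, where

$$k_\varepsilon=k_0+\varepsilon^2rn^\perp,\qquad v_\varepsilon\cdot n=s_0+\varepsilon s,\qquad v_\varepsilon\cdot k_\varepsilon=\omega_0+\varepsilon^2\omega_2. \tag{3.1}$$

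Write $u\odot w=u\otimes w+w\otimes u$. A leading term $\varepsilon A(X)e^{i\phi}u_0+c.c.$ forces at order $\varepsilon^2$ the terms $|A|^2w_0$ and $A^2e^{2i\phi}w_2+c.c.$, where

$$w_0=G(0,0)(u_0\odot\bar u_0)\quad(\text{with }e=n),\qquad w_2=G(2k_0,2\lambda_0)(u_0\otimes u_0).$$

We define the Landau constant by

$$\gamma=\mathfrak f(u_0\odot w_0+\bar u_0\odot w_2). \tag{3.2}$$

The amplitude equation, justified in Section 4, is

$$aA''+sA'+(rd+i\omega_2)A+\gamma|A|^2A=0. \tag{3.3}$$

Let $S=\operatorname{sech}X$, $T=\tanh X$ and $p=1+i\nu$. As $\nu$ runs over $\mathbb R$, the argument of $p(p+1)$ runs over $(-\pi,\pi)$. So if $\gamma/a\notin(-\infty,0]$, we can choose $\nu$ and $\alpha>0$ with $\gamma\alpha^2=ap(p+1)$.

Since $\operatorname{Re}d\ne0$, the relation

$$rd+i\omega_2=-ap^2(1+i\tau) \tag{3.4}$$

defines $r$ and $\omega_2$ as real affine functions of a real parameter $\tau$. Because $(S^p)''=p^2S^p-p(p+1)S^{p+2}$, the pulse $A_0=\alpha S^p$ solves (3.3) at $s=\tau=0$.

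### 3.2. Nondegeneracy of the pulse

After division by $a$, the linearization of (3.3) at $A_0$ is the real-linear operator

$$\mathcal Lw=w''-p^2w+\mathcal Vw,\qquad\mathcal Vw=p(p+1)(2S^2w+S^{2p}\bar w).$$

**Theorem 3.1.** *Let $\nu\in\mathbb R$. The kernel of $\mathcal L$ in $H^2(\mathbb R)$ is the real span of $iA_0$ and $A_0'$. If $w\in H^2(\mathbb R)$, $\tau\in\mathbb R$ and $\varsigma\in\mathbb C$ satisfy*

$$\mathcal Lw=i\tau p^2A_0-\varsigma A_0', \tag{3.5}$$

*then $\tau=\operatorname{Re}\varsigma=0$.*

*Proof.* The two symmetry modes lie in the kernel. The limiting equation $w''=p^2w$ has a stable subspace of real dimension two, so they span it.

In (3.5) put $w=A_0h$, $h'/p=m_1+im_2$ and $\varrho=2S^2\operatorname{Re}h$. Put also

$$f_1+if_2=i\tau p+\varsigma T,\qquad \varsigma=\varsigma_1+i\varsigma_2 .$$

The equation becomes $h''-2pTh'+p(p+1)\varrho=p(f_1+if_2)$. Together with the definition of $\varrho$, this gives

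$$\begin{aligned}
m_1'&=2T(m_1-\nu m_2)-2\varrho+f_1,\\
m_2'&=2T(m_2+\nu m_1)-\nu\varrho+f_2,\\
\varrho'&=-2T\varrho+2S^2(m_1-\nu m_2).
\end{aligned}$$

The quantities $Y=S^2m_2$ and $Z=S^2(\varrho-2Tm_1)$ satisfy the closed system

$$Y'=-\nu Z+S^2f_2,\qquad Z'=\nu(4-6S^2)Y-2TS^2f_1. \tag{3.6}$$

Since $w$ and $w'$ are bounded, $Y$ and $Z$ are $O(e^{-|X|})$. If $\nu=0$, integrating (3.6) over $\mathbb R$ gives $\tau=\varsigma_1=0$.

Let $\nu\ne0$. Eliminating $Z$ gives the Pöschl–Teller equation

$$Y''+\nu^2(4-6S^2)Y=-2\tau(1+\nu^2)TS^2+2\nu\varsigma_1(S^2-S^4)+\varsigma_2(3S^4-2S^2). \tag{3.7}$$

Let $Y_e$ and $Y_o$ be nonzero even and odd solutions of the homogeneous equation. They and their derivatives are bounded. Put $E_j=\int S^jY_e$ and $O_j=\int TS^jY_o$. Testing the homogeneous equation with $S^j$ and $TS^j$ gives

$$(j^2+4\nu^2)E_j=\big(j(j+1)+6\nu^2\big)E_{j+2},\qquad(j^2+4\nu^2)O_j=\big((j+1)(j+2)+6\nu^2\big)O_{j+2}.$$

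If $E_2=0$, then $\int_0^\infty g(S^2)S^2Y_e=0$ for every polynomial $g$. As $S^2$ is monotone on $(0,\infty)$, Weierstrass' theorem would give $Y_e=0$. Hence $E_2\ne0$, and in the same way $O_2\ne0$. Moreover $E_4=\frac23E_2$.

Testing (3.7) with $Y_o$ and $Y_e$ now yields $\tau O_2=0$ and $\nu\varsigma_1E_2=0$. ∎

**Corollary 3.2.** *If $\operatorname{Re}a\ne0$, the map*

$$(w,s,\tau)\mapsto\Big(\mathcal Lw+\tfrac saA_0'-i\tau p^2A_0,\ \operatorname{Re}\int w\,\overline{iA_0},\ \operatorname{Re}\int w\,\overline{A_0'}\Big)$$

*is an isomorphism from $H^2(\mathbb R)\times\mathbb R^2$ to $L^2(\mathbb R)\times\mathbb R^2$.*

*Proof.* It is Fredholm of index zero, since $\partial_X^2-p^2$ is invertible and $\mathcal V$ is relatively compact. It is injective by Theorem 3.1 with $\varsigma=s/a$. ∎

## 4. Lyapunov–Schmidt reduction: existence

**Theorem 4.1.** *Assume Hypothesis 1 and $\gamma/a\notin(-\infty,0]$. Then for small $\varepsilon>0$ there is a traveling wave with all the properties stated in Theorem 1.1.*

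As in Friesecke–Pego [FP], the limit $\varepsilon\to0$ is taken through uniform convergence of Fourier multipliers on a strip.

*Proof.* **Step 1: spaces.** For $j\in\{0,\frac12\}$ let $\mathcal X^j$ consist of the real fields $W=\sum_mW_m(X,z)e^{im\phi}$ with finite norm

$$\sum_m\sum_\pm\int\langle K\rangle^j\big\|\widehat{e^{\pm X/2}W_m}(K)\big\|_{C^0}\,dK .$$

These are Banach algebras, and their elements are $O(e^{-|X|/2})$. By a contour shift, a multiplier holomorphic on $|\operatorname{Im}K|\le\frac12$ is estimated by its supremum on that strip. Let $\mathcal X_c^j$ and $\mathcal X_s^j$ be the parts with $|m|=1$ and $|m|\ne1$.

Use (3.1) and (3.4), and define

$$G_m(K)=G(k,-iv_\varepsilon\cdot k),\qquad k=mk_\varepsilon+\varepsilon Kn .$$

For $u=\varepsilon W^c+\varepsilon^2W^s$, the equation $\hat u=G\,\widehat{u\otimes u}$ becomes

$$W^s=M_\varepsilon^s\big[(W^c+\varepsilon W^s)^{\otimes2}\big],\qquad W^c=M_\varepsilon^c\big[W^c\odot W^s+\varepsilon W^s\otimes W^s\big]. \tag{4.1}$$

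Here $M_\varepsilon^s$ has symbol $G_m$ on the modes $|m|\ne1$, and $M_\varepsilon^c$ has symbol $\varepsilon^2G_m$ on the modes $|m|=1$. Each annihilates the other modes, and each preserves reality for real $(s,\tau)$.

We solve for $(W^c,W^s,s,\tau)\in\mathcal X_c^{1/2}\times\mathcal X_s^0\times\mathbb R^2$. To fix the symmetries, we require the two integrals in Corollary 3.2 to vanish on $A:=\int W_1^c\cdot u^\dagger\,dz$.

**Step 2: symbols.** Allow $(s,\tau)$ to range over a small complex polydisc. On the strip, the polynomial

$$\Gamma(K)=aK^2-isK+ap^2(1+i\tau)$$

satisfies $|\Gamma|\gtrsim\langle K\rangle^2$, because its roots at $s=\tau=0$ have imaginary parts $\pm1$. Let $G_m^0=G(mk_0,m\lambda_0)$. We claim that, uniformly on the strip,

$$\begin{aligned}
\|G_m(K)\|&\lesssim1&&(|m|\ne1),\\
\|G_m(K)-G_m^0\|&\lesssim\min(1,\varepsilon\langle K\rangle)&&(m=0,\pm2),\\
\|\varepsilon^2G_1(K)-\Gamma(K)^{-1}\Pi(k_0)\|&\lesssim\varepsilon\langle K\rangle^{-1/2}.
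\end{aligned} \tag{4.2}$$

Indeed, let $k^0=mk_0+\varepsilon(\operatorname{Re}K)n$. Since $k_0$ is not parallel to $n$, we have $|m|\lesssim|k^0|$. So the arguments of $G_m$ differ from $(k^0,-iv_0\cdot k^0)$ by $O(\varepsilon\langle k^0\rangle)$, and Lemma 2.1 gives the first two bounds.

For $m=1$ and $|\varepsilon K|\le\eta_1$, Taylor's formula gives

$$\varepsilon^{-2}\big(-iv_\varepsilon\cdot k-\lambda(k)\big)=\Gamma(K)+O(\varepsilon\langle K\rangle^3),\qquad\Pi(k)=\Pi(k_0)+O(\varepsilon\langle K\rangle).$$

For small fixed $\eta_1$, (2.4) then bounds the third difference by $C\varepsilon\langle K\rangle^{-1}$. For $|\varepsilon K|\ge\eta_1$, each of its two terms is $O(\varepsilon^{3/2}|K|^{-1/2})$, by Lemma 2.1. This proves (4.2). The mode $m=-1$ follows by conjugation.

Cauchy's estimates give the same bounds for derivatives in $(s,\tau)$. Therefore (4.1) converges in $C^1$ on bounded sets, at rate $\varepsilon^{1/2}$, to the system with symbols $G_m^0$ and $\Gamma^{-1}\Pi(k_0)$.

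**Step 3: the limit system.** Split $W_1^c=Au_0+W^\perp$. The limit system says that

$$W^\perp=0,\qquad W^s=|A|^2w_0+(A^2e^{2i\phi}w_2+c.c.),\qquad A=\Gamma(-i\partial_X)^{-1}\gamma|A|^2A .$$

The last equation is (3.3), and is solved by $A_0$ at $s=\tau=0$.

The linearization there is triangular, with identity blocks for $W^\perp$ and $W^s$. It remains to solve

$$w-(p^2-\partial_X^2)^{-1}\big[\mathcal Vw+\tfrac saA_0'-i\tau p^2A_0\big]=g$$

in the scalar version of $\mathcal X^{1/2}$, with prescribed values of the two integrals.

Put $w=g+h$. Then $\mathcal Lh+\frac saA_0'-i\tau p^2A_0=-\mathcal Vg$, and Corollary 3.2 gives a unique solution with $h\in H^2$. Since $(p^2-\partial_X^2)h=O(e^{-|X|})$, we have $e^{\pm X/2}h\in H^2$. Thus $h\in\mathcal X^{1/2}$, and the linearization is invertible.

The Fourier transforms of $e^{\pm X/2}A_0$ decay exponentially. By (4.2), the limit solution therefore satisfies (4.1) up to $O(\varepsilon)$. The contraction principle gives an exact solution at distance $O(\varepsilon)$. This proves (1.2), and (3.1) gives the estimates on $k_\varepsilon$ and $v_\varepsilon$. The period in the direction $n^\perp$ is $2\pi/|k_\varepsilon\cdot n^\perp|$.

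**Step 4: regularity and pressure.** For fixed $\varepsilon$ we have $\|G_m(K)\|\le C_\varepsilon(1+|m|+|K|)^{-1/2}$. Iterating (4.1) gives all polynomial moments in $(m,K)$. The ordinary differential equations (2.1) gain one $z$-derivative at each iteration, with polynomial loss in $k$. So $u$ is smooth, and all its derivatives decay exponentially in $X$.

By (2.1), the residual of the momentum equation is curl-free, so it is a gradient $\nabla P$. This gradient is periodic along the band and decays exponentially across it. The increment of $P$ over one period is constant and tends to zero as $|X|\to\infty$. Hence $P$ is periodic and bounded. ∎

## 5. The neutral curve

Put $\lambda=-i\beta c$, so that (2.2) reads

$$\mathcal A\Delta_\sigma\psi+2\psi=0,\qquad\mathcal A=U-c+\frac i\beta\Delta_\sigma. \tag{5.1}$$

We write $\mathcal A^{-1}$ for the inverse with Dirichlet conditions. It is symmetric for the bilinear pairing.

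**Proposition 5.1.** *There are $\sigma_*>0$ and positive real-analytic functions $B$, $c_*$ and $\Omega=Bc_*$ on $(0,\sigma_*)$ such that $-i\Omega(\sigma)$ is an algebraically simple eigenvalue of (2.2) at $(\sigma,\beta)=(\sigma,B(\sigma))$. Let $\Lambda(\sigma,\beta)$ be its continuation and $\psi$ its eigenfunction. Then:*

1. *$\operatorname{Re}\Lambda_\beta<0$ on the curve. As $\sigma\to0$, we have $c_*/\sigma\to\frac4{15}$, $Bc_*^5\to8/\pi^2$ and $\sigma B'/B\to-5$.*
2. *If $m\ge1$ is an integer, $\tilde\sigma\ge m^2\sigma$ and $(m,\tilde\sigma)\ne(1,\sigma)$, then $-im\Omega(\sigma)$ is not an eigenvalue at $(\tilde\sigma,mB(\sigma))$.*
3. *With $\tilde\chi=\mathcal A^{-1}(U'\psi)$, we have $\|\Delta_\sigma\psi\|=o(\|\tilde\chi'\|)$ as $\sigma\to0$.*

The curve is Lin's upper branch [Li]. Its existence, simplicity and transversality are proved in [LWZ]. We include a direct proof because parts 2 and 3 need the same estimates. The splitting into a slip problem and a wall layer follows [CLWZ, AH].

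### 5.1. The critical layer and the wall layer

Fix a small $c_0>0$ and $\beta_0\in[\frac14c_0^{-5},c_0^{-9}]$. Set

$$\delta=\beta_0^{-1/3}\lesssim c_0^{5/3},\qquad L=\log(1/c_0).$$

We allow complex $c$ and $\beta$ with $|c-c_0|\le\eta\delta$ and $|\beta-\beta_0|\le\eta\beta_0$, where $\eta$ is a small absolute constant. We take either $\sigma\in[0,\delta^{-2}]$, or complex $\sigma$ with $|\sigma|\le10c_0$. In the latter case we call $\sigma$ *small*. Implied constants are absolute, and in error terms we write $c$ for $c_0$.

Let $\rho=|U-c_0|+\delta$ and $\|w\|_*^2=\int\rho|w|^2+\delta^3|w'|^2$. Let $\|\cdot\|_{*'}$ be the dual norm on $H^{-1}$.

**Lemma 5.2.** *We have $\|\mathcal A^{-1}F\|_*\lesssim\|F\|_{*'}$ and $\|\mathcal A^{-1}F\|_1\lesssim L\|F\|_\infty$.*

*Proof.* Let $\mathcal Aw=F$ with $w\in H^1_0$. Put $I=\delta^3\|w'\|^2$ and $J=\int(U-c_0)^2\rho^{-1}|w|^2$. Testing with $\bar w$ and taking imaginary parts gives

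$$I\lesssim\|F\|_{*'}\|w\|_*+\eta\|w\|_*^2 .$$

The function $(U-c_0)/\rho$ is bounded by $1$, and its derivative by $2/\delta$. Testing with $(U-c_0)\bar w/\rho$ and taking real parts gives

$$J\lesssim\|F\|_{*'}\|w\|_*+\eta\|w\|_*^2+I+I^{1/2}\|w\|_* .$$

Finally, $\|w\|_*^2\lesssim I+J$, by Poincaré's inequality on the two intervals where $|U-c_0|\le2\delta$. For small $\eta$ these inequalities give the first bound, and hence invertibility. The second bound follows from $\int\rho^{-1}\lesssim L$ and Cauchy–Schwarz. ∎

Equation (5.1) preserves parity, so we treat even and odd $\psi$ separately. Let $q=(\sigma-i\beta c)^{1/2}$, with

$$\operatorname{Re}q\ge\tfrac12|q|,\qquad |q|\asymp(\beta_0c_0)^{1/2}\gtrsim c^{-2}.$$

In the even case put $b^0=\cosh qz/\cosh q$ and $h=\cosh\kappa z/\cosh\kappa$. In the odd case replace $\cosh$ by $\sinh$. Since $\mathcal Ab^0=Ub^0$, the function

$$b=b^0-\mathcal A^{-1}(Ub^0)$$

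solves $\mathcal Ab=0$ with the boundary values of $b^0$.

**Lemma 5.3.** *We have $\int(1+|q|U)|b-b^0|\lesssim c/|q|$ and $\|b\|\lesssim|q|^{-1/2}$.*

*Proof.* Let $\Theta=\eta'|q|\min(U,c_0/2)$. On the support of $\Theta'$ we have $\rho\gtrsim\delta^3|q|^2$. So conjugation by $e^\Theta$ changes the form of $\mathcal A$ by $O(\eta')$ in the norm $\|\cdot\|_*$. For small $\eta'$, Lemma 5.2 gives

$$\|e^\Theta(b-b^0)\|_*\lesssim\|\rho^{-1/2}e^\Theta Ub^0\|\lesssim c^{-1/2}|q|^{-3/2}.$$

We also have $\|(1+|q|U)e^{-\Theta}\rho^{-1/2}\|\lesssim(c|q|)^{-1/2}$. In both estimates the region $U\ge c_0/2$ contributes an amount exponentially small in $1/c$.

Cauchy–Schwarz bounds the integral by $Cc^{-1}|q|^{-2}\lesssim c/|q|$. Finally, $\|b-b^0\|\lesssim(\delta c)^{-1/2}|q|^{-3/2}\lesssim|q|^{-1/2}$. ∎

Let $\mathcal K=(-\Delta_\sigma)^{-1}$ with Dirichlet conditions. Its kernel is $O(U(z'))$, and

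$$\mathcal Kb^0=\frac{h-b^0}{q^2-\sigma},\qquad \int b^0h=\frac{2\,(b^0-h)'(1)}{q^2-\sigma}.$$

Lemmas 5.2 and 5.3 therefore give

$$\|\mathcal Kb\|_\infty\lesssim|q|^{-2},\qquad\mathcal Z:=\int bh+2\int h\mathcal A^{-1}\mathcal Kb=\frac2q\big(1+O(c+|\kappa/q|)\big), \tag{5.2}$$

where $|\kappa/q|\lesssim c^{1/3}$. In the even case with small $\sigma$, they also give $\int\mathcal Kb=(2+O(c))q^{-2}$.

**Lemma 5.4.** *For $f,\varphi\in H_0^1$,*

$$\Big|\int\varphi\mathcal A^{-1}f-\int\frac{\varphi f}U\Big|\lesssim cL\|f'\|\|\varphi'\|,\qquad\|\mathcal A^{-1}f\|_1\lesssim\|f'\|. \tag{5.3}$$

*For small $\sigma$ we also have $\delta^{3/2}\|(\mathcal A^{-1}f)'\|\lesssim cL^{1/2}\|f'\|_\infty$.*

*Proof.* Let $\zeta$ be a smooth function of $U/c_0$ that vanishes for $U\le2c_0$ and equals $1$ for $U\ge3c_0$. Put

$$v_f=\frac{\zeta f}{U-c},\qquad r_f=f-\mathcal Av_f=(1-\zeta)f-\frac i\beta\Delta_\sigma v_f .$$

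We use $|f|^2\lesssim U\|f'\|^2$ and Hardy's inequality $\|f/U\|\lesssim\|f'\|$. They give

$$\|v_f\|+c\|v_f'\|\lesssim\|f'\|,\qquad\|r_f\|_{*'}\lesssim(cL)^{1/2}\|f'\|.$$

Since $\mathcal A^{-1}f=v_f+\mathcal A^{-1}r_f$ and $\|w\|_1\lesssim L^{1/2}\|w\|_*$, the $L^1$ bound follows. By symmetry,

$$\int\varphi\mathcal A^{-1}f=\int\varphi v_f+\int r_fv_\varphi+\int r_f\mathcal A^{-1}r_\varphi .$$

Take $\|f'\|=\|\varphi'\|=1$. The first term differs from $\int\varphi f/U$ by at most $C\int c/(U+c)\lesssim cL$. The second is $O(c+\delta^3c^{-2}+\delta)$. The third is $O(cL)$ by Lemma 5.2.

If $\|f'\|_\infty=1$, then $|f|\lesssim U$ and $\|v_f'\|\lesssim c^{-1/2}$. For small $\sigma$ this gives $\|r_f\|_{*'}\lesssim cL^{1/2}$, and the last assertion follows. ∎

**Lemma 5.5.** *With $\tilde c=c+i\sigma/\beta$,*

$$\|\mathcal A^{-1}U-1\|_1\lesssim cL,\qquad\int U\mathcal A^{-1}U=\int U+2\tilde c+O(c^2L).$$

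*For real parameters and small $\sigma$, we have $\operatorname{Im}\int U\mathcal A^{-1}U=\pi c^2+O(c^3)$.*

*Proof.* Take $b$ even. From $\mathcal A(1-b)=U-\tilde c$ we get $\mathcal A^{-1}U=1-b+\tilde c\mathcal A^{-1}1$, which gives the $L^1$ bound. Using this identity twice, together with symmetry,

$$\int U\mathcal A^{-1}U=\int U+2\tilde c+\tilde c^2\int\mathcal A^{-1}1+O(c^3).$$

By Lemma 5.2, it remains only to show that $\operatorname{Im}\int\mathcal A^{-1}1=\pi+O(c)$ in the real case.

We use the classical critical-layer profile $H(s)=i\int_0^\infty e^{-ist-t^3/3}dt$. It satisfies $sH+iH''=1$ and $\int_{\mathbb R}\operatorname{Im}H=\pi$. Integration by parts gives $H=s^{-1}+O(s^{-4})$, $H'=O(s^{-2})$ and $H''=O(s^{-3})$.

Let $\delta_1^3=4(1-c)/\beta$ and $w=\delta_1^{-1}H((U-c)/\delta_1)$. Since $U'^2=4(1-U)$, we have $\mathcal Aw=1+O(\delta)$ uniformly. Hence

$$\|\mathcal A^{-1}1-w\|_1\lesssim|w(1)|\|b\|_1+\delta L\lesssim c .$$

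Changing variables on each half of the channel, where $|U'|=2\sqrt{1-U}$, gives $\operatorname{Im}\int w=\pi+O(c)$. ∎

### 5.2. The dispersion relation

Let $\psi$ have the chosen parity and vanish at the walls. Put $g=\Delta_\sigma\psi(1)$. Equation (5.1) and the conditions $\psi'(\pm1)=0$ are equivalent to

$$\Delta_\sigma\psi=gb-2\mathcal A^{-1}\psi,\qquad\int h\Delta_\sigma\psi=0. \tag{5.4}$$

Set $f=\psi+g\mathcal Kb$, so that $f=2\mathcal K\mathcal A^{-1}\psi$. The second condition gives $g=2\mathcal Z^{-1}\int h\mathcal A^{-1}f$. Thus eigenfunctions correspond bijectively to nonzero $f\in H^1_0$ such that

$$\mathcal B(f,\varphi):=\int(f'\varphi'+\sigma f\varphi)-2\int\varphi\mathcal A^{-1}f+\frac4{\mathcal Z}\Big(\int h\mathcal A^{-1}f\Big)\Big(\int\mathcal Kb\,\mathcal A^{-1}\varphi\Big) \tag{5.5}$$

vanishes for all $\varphi\in H^1_0$ of the same parity. By (5.2), (5.3) and Lemma 5.5,

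$$\mathcal B=\mathcal B_0+\sigma\int f\varphi+\mathcal E,\qquad \mathcal B_0(f,\varphi)=\int f'\varphi'-2\int\frac{f\varphi}U,$$

where $\|\mathcal E\|\lesssim cL$ and, in the even case, $\mathcal E(U,U)=-4\tilde c+O(c^2L)$.

The functions $UP_j'$, with $P_j$ the Legendre polynomials, solve $-f''=j(j+1)f/U$ and form an orthogonal basis of $H_0^1$. Hence $\mathcal B_0(U,\cdot)=0$, and $\mathcal B_0(f,\bar f)\ge\frac23\|f'\|^2$ when $\int f=0$.

**Lemma 5.6.** *For real parameters there is no odd eigenfunction, and there is no even eigenfunction if $\sigma\ge4c$.*

*Proof.* Write $f=tU+f_\perp$ with $\int f_\perp=0$. Then

$$\operatorname{Re}\mathcal B(f,\bar f)\ge\tfrac23\|f_\perp'\|^2+\sigma\|f\|^2-(4+o(1))c|t|^2-CcL\|f_\perp'\|\big(|t|+\|f_\perp'\|\big).$$

In the odd case $t=0$, and the form is coercive. If $\sigma\ge4c$, then $\int U^2=\frac{16}{15}$ gives $\sigma\|f\|^2\ge\frac{64}{15}c|t|^2-Cc|t|\|f_\perp\|$. Young's inequality gives coercivity again. ∎

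Now let $\sigma$ be small and the parity even. There is a unique $f=U+f_\perp$ with $\int f_\perp=0$ such that $\mathcal B(f,\varphi)=0$ whenever $\int\varphi=0$. It satisfies $\|f_\perp'\|\lesssim cL$. The eigenvalues are exactly the zeros of the holomorphic function

$$D(\sigma,c,\beta):=\mathcal B(f,U)=\tfrac{16}{15}\sigma-4c+O(c^2L^2). \tag{5.6}$$

This function does not depend on the choice of $(c_0,\beta_0)$.

**Lemma 5.7.** *For real parameters and small $\sigma\ge0$, we have $\|f_\perp'\|_\infty\lesssim cL$ and*

$$\operatorname{Im}D=-2\pi c^2+4\sqrt2\,(\beta c)^{-1/2}+O(c^3L^2). \tag{5.7}$$

*Proof.* Since $\mathcal B(f,\varphi)=\frac34D\int\varphi$ for even $\varphi$,

$$-f_\perp''=2(\mathcal A^{-1}U-1)+2\mathcal A^{-1}f_\perp-\sigma f-2g\mathcal A^{-1}\mathcal Kb+\tfrac34D .$$

As $|g|\lesssim|q|$, each term on the right is $O(cL)$ in $L^1$. This proves the first claim.

Next, $D=\mathcal B(f,\bar f)$. For $w=\mathcal A^{-1}F$,

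$$N(F)^2:=\operatorname{Im}\int\bar F\mathcal A^{-1}F=\beta^{-1}\big(\|w'\|^2+\sigma\|w\|^2\big),$$

so $N$ is a seminorm. Lemma 5.5 gives $N(U)^2=\pi c^2+O(c^3)$, and Lemma 5.4 gives $N(f_\perp)\lesssim c^2L^{3/2}$. Hence $N(f)^2=\pi c^2+O(c^3L^2)$.

Both $\mathcal A^{-1}f$ and $\mathcal A^{-1}\bar f$ equal $1+O(cL)$ in $L^1$. By (5.2) and the formula for $\int\mathcal Kb$, the last term of (5.5) is then $(8/q)(1+O(cL))$. Taking imaginary parts gives (5.7). ∎

### 5.3. Proof of Proposition 5.1

**Derivatives.** Consider real points with $0\le\sigma\le4c$ and $\xi:=\beta c^5\in[\frac12,1]$. There $\delta\asymp c^{5/3}$ and $|q|\asymp c^{-2}$. Cauchy's estimates in (5.6) give

$$D_\sigma=\tfrac{16}{15}+o(1),\qquad D_c=-4+O(c^{1/3}L^2),\qquad\beta D_\beta=O(c^2L^2). \tag{5.8}$$

In the variables $(\sigma/c_0,c/\delta,\beta/\beta_0)$, the remainder in (5.7) is $O(c^3L^2)$. By Cauchy's estimates again, its derivatives of any fixed order are $O(c^2L^2)$. Interpolating between $C^0$ and $C^{20}$ bounds its first derivatives by $Cc^{2.9}$. As $c^{2.9}c/\delta=o(c^2)$, applying $c\partial_\sigma$, $c\partial_c$ or $\beta\partial_\beta$ to the remainder gives $o(c^2)$.

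**The curve.** Use the coordinates $(\sigma,c,\xi)$. By (5.6) and (5.8), $\operatorname{Re}D=0$ has a unique solution $c(\sigma,\xi)\in[\sigma/4,\sigma/3]$. It is analytic, with

$$c/\sigma\to\tfrac4{15},\qquad c_\sigma\to\tfrac4{15},\qquad c_\xi=O(c^2L^2).$$

On this surface,

$$c^{-2}\operatorname{Im}D=-2\pi+4\sqrt2\,\xi^{-1/2}+o(1),$$

and the error remains $o(1)$ after applying $\partial_\xi$ or $\sigma\partial_\sigma$. So there is a unique zero $\xi(\sigma)$. It is analytic, with $\xi\to8/\pi^2$ and $\sigma\xi'\to0$. This defines $c_*$ and $B=\xi c_*^{-5}$, and proves the limits in part 1.

The eigenspace is one-dimensional, by Lemma 5.6 and the construction of $D$. A Jordan chain would solve (5.1) up to $O((c-c_*)^2)$. Repeating the reduction with this error would give $D=O((c-c_*)^2)$, contrary to (5.8). So the eigenvalue is simple, and

$$\operatorname{Re}\Lambda_\beta=-\operatorname{Im}(\beta D_\beta/D_c)=-\big(\tfrac\pi4+o(1)\big)c_*^2<0 .$$

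**Nonresonance.** An eigenvalue as in part 2 has wave speed $c=c_*(\sigma)$. By (2.3), $\tilde\sigma\le(mB)^{2/3}$ and $m^2\le B\sigma^{-3/2}$. Thus $mB\lesssim c^{-33/4}$, and the parameters lie in the range of Section 5.1.

Lemma 5.6 forces the eigenfunction to be even and $\tilde\sigma<4c$. Since $\sigma\ge3c$, this gives $m=1$. But $\operatorname{Re}D$ is strictly increasing in its first argument on $[0,4c]$, so $\tilde\sigma=\sigma$.

**The eigenfunction.** Normalize $\psi=U+f_\perp-g\mathcal Kb$. By (5.4) and Lemmas 5.2 and 5.3,

$$\|\Delta_\sigma\psi\|\lesssim|q|^{1/2}+(L/\delta)^{1/2}\lesssim c^{-1}.$$

By Lemma 5.7 and (5.2), $\psi=(1+o(1))c$ where $|U-c|\le\delta$.

Let $\varphi_0\ge0$ be a nonzero even bump function supported in $(-1,1)$. Put $\varphi=U'\varphi_0((U-c)/\delta)$ for $z<0$, and $\varphi=0$ for $z>0$. Then $(U-c)\varphi$ is the derivative of a function of size $O(\delta^2)$ supported in $|U-c|\le\delta$. Testing $\mathcal A\tilde\chi=U'\psi$ with $\varphi$ gives

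$$c\delta\lesssim\Big|\int U'\psi\varphi\Big|\lesssim\delta^{5/2}\|\tilde\chi'\|.$$

So $\|\tilde\chi'\|\gtrsim c^{-3/2}$, which proves part 3. ∎

## 6. From the neutral curve to localized bands

Normalize $\|\psi\|=1$. By parts 1 and 3 of Proposition 5.1, we may decrease $\sigma_*$ so that $B'<0$ and

$$M(\sigma):=\|\Delta_\sigma\psi\|^2+\Big(\frac{2\sigma B'}B-1\Big)\big(\|\tilde\chi'\|^2+\sigma\|\tilde\chi\|^2\big)<0\qquad\text{on }(0,\sigma_*). \tag{6.1}$$

### 6.1. Oblique neutral modes

For large $R$ there is a unique $\sigma_R\in(0,\sigma_*)$ with $B(\sigma_R)=R\sqrt{\sigma_R}$, and $\sigma_R\to0$ as $R\to\infty$. For $\sigma\in[\sigma_R,\sigma_*)$ put

$$\kappa=\sqrt\sigma,\qquad B^\perp=(R^2\sigma-B^2)^{1/2}.$$

Define unit vectors $e$ and $n$ by

$$R\kappa e_1=Be+B^\perp e^\perp,\qquad n=\frac{B^\perp e+(2\sigma B'-B)e^\perp}{|B^\perp e+(2\sigma B'-B)e^\perp|}. \tag{6.2}$$

Let $k_0=\kappa e$ and $\omega_0=\Omega(\sigma)$. Then (H1) holds, with $\lambda(k)=\Lambda(k\cdot k,Rk_1)$. By (6.2),

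$$Rn_1=2B'\,k_0\cdot n, \tag{6.3}$$

so $n$ is tangent to the curve $\operatorname{Re}\lambda=0$. Thus $s_0=2\Omega'\,k_0\cdot n$ is real. Finally, set

$$y_R(\sigma):=(e\cdot n)^2=\frac{R^2\sigma-B^2}{R^2\sigma-B^2+(2\sigma B'-B)^2}. \tag{6.4}$$

For fixed $\sigma$, this is strictly increasing in $R$.

### 6.2. The mean flow and the Landau constant

**Lemma 6.1.** *There is a real-analytic function $\gamma_0:(0,\sigma_*)\to\mathbb C$, independent of $R$, such that with $y=y_R(\sigma)$,*

$$a=i\Omega'+\Lambda_\beta B'+2\sigma y\,(i\Omega''+\Lambda_\beta B''),\qquad\gamma=\gamma_0+\frac{3\sigma M}{4B}\,\Lambda_\beta\,y. \tag{6.5}$$

*Proof.* Along the line $k_0+\ell n$, (6.3) shows that the arguments of $\Lambda$ are

$$(\sigma,B)+2\ell(k_0\cdot n)(1,B')+(\ell^2,0).$$

Differentiating the identity $\Lambda(\sigma,B(\sigma))=-i\Omega(\sigma)$ once and twice gives the formula for $a$.

We turn to $\gamma$. Let $u_h$ and $u_3$ be the horizontal and vertical parts of $u_0$, and let $w_*\in H^1_0$ solve $w_*''=2\operatorname{Re}(\bar u_3u_h)'$. By (2.1) at $\kappa=0$, the vector $w_0''-w_*''$ is a constant multiple of $n$, and $\int w_0\cdot n=0$. Therefore

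$$w_0=w_*-\tfrac34(Q\cdot n)\,Un,\qquad Q:=\int w_*=\operatorname{Re}\int U'\bar u_3u_h. \tag{6.6}$$

The last identity follows by testing the equation for $w_*$ with $U$.

Define $\gamma_0=\mathfrak f(u_0\odot w_*+\bar u_0\odot w_2)$. The functional $\mathfrak f$ sees only components in the plane of $e$ and $e_3$. By triangularity, those components of $u_0$, $u^\dagger$, $w_*$ and $w_2$ solve problems that involve only $\sigma$ and $B(\sigma)$. The problem for $w_2$ is invertible, by part 2 of Proposition 5.1. Since $\gamma_0$ is unaffected by the phase of $\psi$, it is an analytic function of $\sigma$ alone.

Differentiating (2.1) in $\beta$ gives

$$\kappa\Lambda_\beta=-\int(i\kappa Uu_0+U'u_3e)\cdot u^\dagger .$$

Hence $\mathfrak f(u_0\odot Un)=\kappa(e\cdot n)\Lambda_\beta$, and (3.2) becomes

$$\gamma=\gamma_0-\tfrac34\kappa\,(e\cdot n)(Q\cdot n)\,\Lambda_\beta. \tag{6.7}$$

It remains to find $Q$. The $e^\perp$ component of $u_0$ is $(B^\perp/B)\tilde\chi$. Test the homogeneous equation (2.1) with the part of $\bar u_0$ in the plane of $e$ and $e_3$, and then with its $e^\perp$ part. Taking real parts gives

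$$Q\cdot e=-\frac\kappa B\|\Delta_\sigma\psi\|^2,\qquad Q\cdot e^\perp=-\frac{\kappa B^\perp}{B^2}\big(\|\tilde\chi'\|^2+\sigma\|\tilde\chi\|^2\big).$$

By (6.2), $B^\perp\,e^\perp\cdot n=(2\sigma B'-B)\,e\cdot n$. So $Q\cdot n=-\kappa M(e\cdot n)/B$, and (6.7) gives (6.5). ∎

### 6.3. Proof of Theorem 1.1

**The nonlinear condition.** Regard $y$ in (6.5) as a free variable, and put $\Phi(\sigma,y)=\operatorname{Im}(\gamma\bar a)$. This is a polynomial of degree at most two in $y$. Its coefficients are analytic in $\sigma$ and independent of $R$. The coefficient of $y^2$ is

$$-\frac{3\sigma^2}{2B}\,M\,\Omega''\operatorname{Re}\Lambda_\beta. \tag{6.8}$$

Since $\Omega\asymp\sigma^{-4}$, the function $\Omega$ is not affine. Fix $\sigma_1$ with $\Omega''(\sigma_1)\ne0$. By (6.1) and Proposition 5.1, (6.8) is nonzero at $\sigma_1$, so $\Phi(\sigma_1,\cdot)$ has at most two zeros.

As $y_R(\sigma_1)$ is strictly increasing in $R$, there is $R_0$ such that

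$$\sigma_R<\sigma_1\quad\text{and}\quad\Phi(\sigma_1,y_R(\sigma_1))\ne0\qquad\text{for all }R\ge R_0 .$$

Fix such an $R$. The function $\sigma\mapsto\Phi(\sigma,y_R(\sigma))$ is analytic on a neighborhood of $[\sigma_R,\sigma_1]$ and is not identically zero. It therefore has no zero in some interval $(\sigma_R,\sigma_R+\eta)$. On that interval $\gamma/a$ is not real.

**The linear conditions.** At $\sigma=\sigma_R$ we have $e=e_1$, $n=-e_2$ and $y=s_0=0$. Moreover,

$$\operatorname{Re}a=B'\operatorname{Re}\Lambda_\beta>0,\qquad\operatorname{Re}\partial_{k_1}\lambda=(R-2\kappa B')\operatorname{Re}\Lambda_\beta<0 .$$

So (H2) holds at and near $\sigma_R$.

At $\sigma=\sigma_R$, the vector $k=mk_0+\ell n$ has parameters $(m^2\sigma_R+\ell^2,mB)$, and $v_0\cdot k=m\Omega$. Condition (H3) follows from part 2 of Proposition 5.1 if $m\ge1$, from conjugation if $m\le-1$, and from (2.3) if $m=0$.

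We check that (H3) persists for $\sigma$ near $\sigma_R$.

- By (2.3), a resonance requires $|k|^2\le R$. So only a fixed compact set of $(m,\ell)$ matters.
- Away from $(m,\ell)=(\pm1,0)$, invertibility of (2.1) persists by continuity in $(\kappa,\vartheta,\lambda)$. This includes $\kappa=0$.
- Near $(1,0)$, the only relevant eigenvalue is $\lambda(k)$. Its real part is $-\ell^2\operatorname{Re}a+O(\ell^3)$ uniformly, which is nonzero for small $\ell\ne0$. The point $(-1,0)$ follows by conjugation.

**Conclusion.** After decreasing $\eta$, Theorem 4.1 applies at every $\sigma\in(\sigma_R,\sigma_R+\eta)$. By (6.2) and (6.3), $n_1$ is continuous in $\sigma$, vanishes at $\sigma_R$, and is nonzero for $\sigma>\sigma_R$. The directions $\pm n$ therefore cover all small nonzero tilts of one sign. The reflection $x_2\mapsto-x_2$ gives the other sign. ∎

**Remark 6.2.** By Section 4, the average of $V_\varepsilon$ along the band is $\varepsilon^2\alpha^2\operatorname{sech}^2(\varepsilon n\cdot x)\,w_0(z)+O(\varepsilon^3)$. By (6.6), $\int w_0=(Q\cdot n^\perp)n^\perp$. Since $Q\cdot e<0$, each band of small tilt carries a mean jet parallel to itself and directed upstream.

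## References

[AH] Y. Almog and B. Helffer, *On the stability of symmetric flows in a two-dimensional channel*, arXiv preprint (2022).

[AM1] A. Afendikov and A. Mielke, *Bifurcation of homoclinic orbits to a saddle-focus in reversible systems with SO(2)-symmetry*, J. Differential Equations 159 (1999).

[AM2] A. Afendikov and A. Mielke, *Multi-pulse solutions to the Navier–Stokes problem between parallel plates*, Z. Angew. Math. Phys. 52 (2001).

[CLWZ] Q. Chen, T. Li, D. Wei and Z. Zhang, *Transition threshold for the 2-D Couette flow in a finite channel*, Arch. Ration. Mech. Anal. 238 (2020).

[DHS] A. Davey, L. M. Hocking and K. Stewartson, *On the nonlinear evolution of three-dimensional disturbances in plane Poiseuille flow*, J. Fluid Mech. 63 (1974).

[FP] G. Friesecke and R. L. Pego, *Solitary waves on FPU lattices I*, Nonlinearity 12 (1999).

[GB] J. F. Gibson and E. Brand, *Spanwise-localized solutions of planar shear flows*, J. Fluid Mech. 745 (2014).

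[GGN] E. Grenier, Y. Guo and T. Nguyen, *Spectral instability of general symmetric shear flows in a two-dimensional channel*, Adv. Math. 292 (2016).

[HS] L. M. Hocking and K. Stewartson, *On the nonlinear response of a marginally unstable plane parallel flow to a two-dimensional disturbance*, Proc. Roy. Soc. London A 326 (1972).

[La] M. J. Landman, *Solutions of the Ginzburg–Landau equation of interest in shear flow transition*, Stud. Appl. Math. 76 (1987).

[Li] C. C. Lin, *The Theory of Hydrodynamic Stability*, Cambridge University Press, 1955.

[LWZ] H. Li, Y. Wang and Z. Zhang, *Neutral curves and traveling waves in plane Poiseuille flow*, arXiv:2607.21265.

[PDH] C. S. Paranjape, Y. Duguet and B. Hof, *Oblique stripe solutions of channel flow*, J. Fluid Mech. 897 (2020), A7.

[SGB] T. M. Schneider, J. F. Gibson and J. Burke, *Snakes and ladders: localized solutions of plane Couette flow*, Phys. Rev. Lett. 104 (2010).

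[Sq] H. B. Squire, *On the stability for three-dimensional disturbances of viscous fluid flow between parallel walls*, Proc. Roy. Soc. London A 142 (1933).

[SS] K. Stewartson and J. T. Stuart, *A non-linear instability theory for a wave system in plane Poiseuille flow*, J. Fluid Mech. 48 (1971).

[WB] S. J. Walters and A. P. Bassom, *The critical Reynolds number of plane Poiseuille flow: existence, rigorous enclosure, and spectral stability below it*, arXiv:2612.03003.

[WZ] A. Wheeler and K. Zumbrun, *Convective Turing bifurcation with conservation laws*, arXiv:2305.16457.

[ZE] S. Zammert and B. Eckhardt, *Streamwise and doubly-localised periodic orbits in plane Poiseuille flow*, J. Fluid Mech. 761 (2014).
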